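# Failure of the law of large numbers at the Euler scale for an exclusion process with product invariant measures

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct a translation invariant, nearest-neighbor exclusion process on $\mathbb Z$, with at most $K$ particles per site, which has no deterministic hydrodynamic limit in the Euler scaling. Every allowed jump has positive rate, and every homogeneous product binomial measure is invariant. For an open set of Riemann data, and from every configuration which realizes them, a macroscopic jam forms with positive probability and is avoided with positive probability. Either outcome can be forced by changing a number of sites which diverges arbitrarily slowly. The initial macroscopic profile therefore determines neither the later profile nor its law, whatever admissibility criterion is imposed on the hydrodynamic equation.

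## 1. Introduction

A hydrodynamic limit is a law of large numbers. On large scales, the empirical density of a conservative particle system should become deterministic, and should depend on the initial configuration only through its macroscopic profile (see [12]). For an asymmetric system on $\mathbb Z$ with one conserved quantity, the relevant scaling is hyperbolic, and the expected equation is a scalar conservation law. Its solutions develop shocks and its weak solutions are not unique, so two questions arise. Does the density have a deterministic limit? If it does, which weak solution is selected?

Both questions are settled for *attractive* systems, where the limit is the entropy solution. This was proved by Rezakhanlou [16] for product invariant measures, and in one dimension by Bahadoran, Guiol, Ravishankar and Saada [1, 2] without explicit invariant measures. Erignoux, Simon and Zhao [6] treated the asymmetric facilitated exclusion process, which is not attractive, by mapping it to an attractive zero-range process. The limit is again the entropy solution.

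When no such hidden monotonicity is available, Yau's relative entropy method [18] identifies the limit as long as the solution is smooth. After shocks appear, compensated compactness applies to certain models if one adds a stirring whose rate diverges with the scaling parameter [10, 11]. The introduction of [7] discusses the gap between these methods.

For a non-convex flux, the theory of nonclassical shocks [13] suggests that the answer to the second question may depend on microscopic details. One could still hope that each reasonable model has a deterministic limit, described by an admissibility rule of its own. We show that this is false: **the answer to the first question is negative**. Our example is a misanthrope-type process [4] without the monotonicity assumption, and it has two properties.

1. Started from suitable Riemann data, its empirical density remains random in the limit, along every subsequence. This happens even if the initial configuration is deterministic.
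2. Initial distributions which differ only on a macroscopically negligible set of sites can lead to different macroscopic behaviors, with probability tending to one.

These statements are made precise in Theorems 1 and 2.

Related phenomena are known in other settings. Regularized conservation laws can have several stable solutions for one Riemann problem [3]. Spontaneous symmetry breaking occurs in open systems with two species [8]. A second class particle chooses a random speed in a rarefaction fan [9], although this has no effect on the density. In turbulence, the persistence of randomness as the noise vanishes is called *spontaneous stochasticity* [14].

Two difficulties are specific to our problem.

- The rates must preserve product measures exactly. We obtain them as a stochastic version of a two-point numerical flux, borrowing the notions of E-scheme [15] and of entropy stable flux [17].
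- The noise does not vanish, since $K$ is fixed. Every finite pattern is eventually created, including seeds of the competing behavior, so each behavior must recover from accidents of all sizes. We prove this with Lyapunov functions modeled on the doubling of variables for viscosity solutions [5].

### 1.1. Outline of the paper

Section 2 states the results and describes the mechanism behind them. The dynamics is constructed in Section 3, and the Lyapunov functions are introduced in Section 4. Sections 5 and 6 prove the stability of the two macroscopic behaviors. Section 7 concludes the proofs.

### 1.2. General notations

Configurations are elements $\eta$ of $\{0,\dots,K\}^{\mathbb Z}$, and $u_x=\eta_x/K$ is the density at site $x$. We write $\mathbb P_\eta$ for the law of the process started from $\eta$, and $z^\pm=\max(\pm z,0)$. The letter $C$ denotes absolute constants, and $C_\theta$ denotes constants which depend only on a parameter $\theta$. We fix once and for all
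$$A=10^4,\qquad H=10^8,\qquad \alpha=10^{-3},\qquad \beta=10^{-7},\qquad \varepsilon=10^{-4}.$$

## 2. Main results

### 2.1. The generalized exclusion process

We consider generators of the form
$$\mathscr LF(\eta)=\sum_{x\in\mathbb Z}\Big\{p_+(\eta_x,\eta_{x+1})\big(F(\eta^{x,x+1})-F(\eta)\big)+p_-(\eta_x,\eta_{x+1})\big(F(\eta^{x+1,x})-F(\eta)\big)\Big\},$$
where $\eta^{x,y}$ is obtained by moving one particle from $x$ to $y$. Let $\nu_\rho$ be the product measure with Binomial$(K,\rho)$ marginals.

**Definition 1.** The process is *regular* if

- (i) $p_+(n,m)>0$ exactly when $n\ge1$ and $m\le K-1$, and $p_-(n,m)>0$ exactly when $m\ge 1$ and $n\le K-1$;
- (ii) $\nu_\rho$ is invariant for every $\rho\in[0,1]$.

The hydrodynamic equation expected for a regular process is
$$\partial_t\rho+\partial_vJ_K(\rho)=0,\qquad J_K(\rho)=K^{-1}E_{\nu_\rho}\big[(p_+-p_-)(\eta_0,\eta_1)\big].\tag{2.1}$$

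### 2.2. Absence of a hydrodynamic limit

We say that $\eta$ *has densities* $(\rho_-,\rho_+)$ if $n^{-1}\sum_{x=1}^nu_{\pm x}\to\rho_\pm$. Let $Q_t$ be the net number of particles which have crossed the bond $(0,1)$ to the right by time $t$, and let
$$m_t=\frac1t\sum_{0<x\le t}u_x(t).$$
Define the disjoint events
$$\mathsf{Flow}=\Big\{\limsup_{t\to\infty} m_t\le\tfrac12,\ \limsup_{t\to\infty}\tfrac{Q_t}{Kt}\le-2\Big\},\qquad \mathsf{Jam}=\Big\{\liminf_{t\to\infty} m_t\ge\tfrac9{10},\ \liminf_{t\to\infty}\tfrac{Q_t}{Kt}\ge-1\Big\}.$$

**Theorem 1** (Two macroscopic futures). *There exist $K$ and a regular process with the following property. For all $\rho_-\in(0,0.04)$ and $\rho_+\in(0.71,0.79)$, and every configuration $\eta$ with densities $(\rho_-,\rho_+)$,*
$$\mathbb P_\eta(\mathsf{Flow})>0\qquad\text{and}\qquad\mathbb P_\eta(\mathsf{Jam})>0.$$

Let $\mu$ be the product measure with the marginals of $\nu_{\rho_-}$ on $x\le0$ and those of $\nu_{\rho_+}$ on $x>0$. The empirical measure in the Euler scaling is
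$$\pi^N_t=\frac1N\sum_{x\in\mathbb Z}u_x(Nt)\,\delta_{x/N}.$$
For each $t$, the sequence $(\pi_t^N)_N$ is tight for the vague topology.

**Theorem 2** (No hydrodynamic limit). *Take the process and the densities of Theorem 1.*

*(I) Start the process from $\mu$. There is $c>0$ such that, for every $t>0$, every limit point in law $\pi$ of $(\pi_t^N)_N$ satisfies*
$$P\big(\pi([0,t])\le \tfrac12t\big)\ge c\qquad\text{and}\qquad P\big(\pi([0,t])\ge\tfrac9{10}t\big)\ge c.\tag{2.2}$$
*In particular, no subsequence has a deterministic limit.*

*(II) Let $\lambda\in[0,1]$, and let $T_N\to\infty$ be integers with $T_N=o(N)$. There are initial distributions $\mu_N$, obtained from $\mu$ by modifying only the sites in $(-T_N,T_N]$, for which the two probabilities in (2.2) equal $\lambda$ and $1-\lambda$, for every $t>0$ and every limit point.*

**Remark 1.** On $\mathsf{Jam}$ the density exceeds $\max(\rho_-,\rho_+)$, which the entropy solution of (2.1) cannot do. Theorem 2 also excludes every other selection rule. By part (II), this includes random rules which depend only on the macroscopic initial profile.

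**Remark 2.** The example is not finely tuned. The proof uses the rates only through their positivity and the estimates of Lemma 3. Hence the conclusions hold for all rates satisfying (i) which are close enough to ours.

**Remark 3.** The mapping used in [6] turns $\eta_x$ into the number of particles between two consecutive empty sites. It transforms our process into a nearest-neighbor exclusion process with one particle per site and rates of finite range, in which $-Q_t$ is the displacement of a tagged empty site. The law of large numbers for this displacement is a key step in [6], and it fails here.

**Remark 4.** Our value of $K$ is large and not explicit, and the flux is not convex. We do not prove that $\mathsf{Flow}\cup\mathsf{Jam}$ has probability one, or that $\pi_t^N$ converges in law.

### 2.3. Strategy of the proof

For large $K$, the process is close to a finite difference scheme for a flux $J$. This flux vanishes at low densities. It has tall peaks at $0.2$ and $0.6$, equals $-3$ near $0.4$ and $-1$ near $0.75$, and has a deep valley at $0.9$. The scheme obeys the usual comparison inequalities except at a *wall*, that is, a bond with a nearly empty site on its left and a dense site on its right. A wall carries no current.

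Particles in the right half-line drift to the left, and two evolutions are possible.

- **Flow.** A region of density about $0.4$ opens around the origin. A wall created by accident has a finite pocket of low or high density on one of its sides. The peaks of $J$ quickly remove this pocket.
- **Jam.** A wall stays near the origin, and particles pile up against it. If the wall breaks, the valley of $J$ brings high density back to it.

In both cases a region whose size grows linearly in time stores the choice that was made.

## 3. Construction of the dynamics

### 3.1. The macroscopic current

Let $J$ be the piecewise linear function on $[0,1]$ with the following nodes.

| $r$ | 0 | 0.15 | 0.2 | 0.3 | 0.35 | 0.45 | 0.5 | 0.6 | 0.65 | 0.7 | 0.8 | 0.9 | 1 |
|---|---|---|---|---|---|---|---|---|---|---|---|---|---|
| $J(r)$ | 0 | 0 | $H$ | 0 | $-3$ | $-3$ | 0 | $H$ | 0 | $-1$ | $-1$ | $-A$ | 0 |

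Let $f$ equal $0$ on $[0,0.3]\cup[0.65,1]$, equal $-3$ on $[0.35,0.6]$, and be linear on the two remaining intervals.

The function $q(r)=J(r)/(r(1-r))$ extends to a Lipschitz function on $[0,1]$. Set
$$\bar q(a,b)=\int_0^1q\big(a+z(b-a)\big)\,dz,\qquad G_0(a,b)=a(1-b)\,\bar q(a,b)^+-b(1-a)\,\bar q(a,b)^-.$$
Then $G_0(r,r)=J(r)$. Let $\kappa$ be a Lipschitz constant of $G_0$ for the $\ell^1$ norm.

Choose continuous functions $\chi,\zeta:[0,1]\to[0,1]$ such that $\chi=1$ on $[0,0.11]$, $\chi=0$ on $[0.12,1]$, $\zeta=0$ on $[0,0.13]$ and $\zeta=1$ on $[0.15,1]$. Define
$$G_1(a,b)=G_0(a,b)+\kappa\,\zeta(a\vee b)(a-b),\qquad G(a,b)=G_1(a,b)+\chi(a)\big(f(b)-G_1(a,b)\big)^+.$$

**Lemma 1.** *One has $G(a,b)=G_0(a,b)+\sigma(a,b)(a-b)$ for a continuous function $\sigma\ge0$. Moreover:*

- **(G1)** *If $a\ge r\ge b$, then $G(a,b)\ge J(r)$.*
- **(G2)** *If $a\le r\le b$, then $G(a,b)\le\max(J(r),f(b))\le J(r)^+$. If in addition $a\ge0.2$, then $G(a,b)\le J(r)$.*
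- **(G3)** *If $a\le0.11$, then $G(a,b)\ge f(b)$.*

*Proof.* For $r$ between $a$ and $b$, we have $|G_0(a,b)-J(r)|\le\kappa|a-b|$, and this difference vanishes if $a\vee b\le0.15$. Hence $G_1(a,b)\ge J(r)$ when $a\ge r\ge b$, and $G_1(a,b)\le J(r)$ when $a\le r\le b$. Properties (G1)–(G3) follow from the definition of $G$.

If $a<0.12$ and $b\le0.13$, then $G_1=0=f(b)$. So $G\ne G_1$ is possible only if $a<0.12$ and $b>0.13$. This region stays away from the diagonal, so $\sigma$ is continuous.

It remains to check that $\sigma\ge0$ in this region. We have $q=0$ on $[0,0.15]$, $q\ge0$ on $[0,0.3]$, $\int_0^{0.3}q\ge0.3H$, and $q\ge-12A$ everywhere. Therefore $\bar q(a,b)\ge0$, and $G_0\ge0\ge f(b)$. Since also $G_1\le G_0$ there, we get $G\le G_0$. ∎

### 3.2. The microscopic rates

Put $g(n)=K\sum_{k=0}^{n-1}q(k/K)$.

**Lemma 2.** *There is a function $B$ on $\{0,\dots,K-1\}^2$ such that $|B(k,l)-\bar q(k/K,l/K)|\le CK^{-1/2}$ and, for $0\le n,m\le K$,*
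$$n(K-m)B(n-1,m)-m(K-n)B(n,m-1)=g(n)-g(m).\tag{3.1}$$
*Terms with a vanishing prefactor are omitted.*

*Proof.* Consider the two-site generator
$$\mathcal A_K\psi(n,m)=n(K-m)\big[\psi(n-1,m+1)-\psi(n,m)\big]+m(K-n)\big[\psi(n+1,m-1)-\psi(n,m)\big].$$
On each line $n+m=\text{const}$, it is irreducible and reversible for the weights $\binom Kn\binom Km$. These weights are symmetric in $(n,m)$, so the equation $-\mathcal A_K\psi=g(n)-g(m)$ has a solution. The function $B(k,l)=\psi(k+1,l)-\psi(k,l+1)$ satisfies (3.1).

Subtracting (3.1) at $(k,l+1)$ from (3.1) at $(k+1,l)$ gives
$$(2K-\mathcal A_{K-1})B(k,l)=K\big[q(k/K)+q(l/K)\big].$$
Consequently,
$$B(k,l)=\tfrac12E\big[q(k_\xi/K)+q(l_\xi/K)\big],$$
where $(k_t,l_t)$ is the chain with generator $\mathcal A_{K-1}$ started from $(k,l)$, and $\xi$ is an independent exponential time of rate $2K$.

The sum $k_t+l_t$ is constant. The difference $z_t=k_t-l_t$ has drift $-2(K-1)z_t$, and makes jumps of size $2$ at total rate at most $(K-1)^2$. So $z_t$ has mean $e^{-2(K-1)t}z_0$ and variance at most $K$. Since $e^{-2K\xi}$ is uniform on $[0,1]$ and $q$ is Lipschitz, the estimate on $B$ follows. ∎

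We now define
$$w_\pm(k,l)=B(k,l)^\pm+\sigma(k/K,l/K)+1/K$$
and
$$p_+(n,m)=\frac{n(K-m)}K\,w_+(n-1,m),\qquad p_-(n,m)=\frac{m(K-n)}K\,w_-(n,m-1).\tag{3.2}$$

**Lemma 3.** *The process with rates (3.2) is regular. Moreover $p_\pm\le CK$, and*
$$\max_{n,m}\big|K^{-1}(p_+-p_-)(n,m)-G(n/K,m/K)\big|\xrightarrow[K\to\infty]{}0.$$

*Proof.* The estimates follow from Lemmas 1 and 2, together with the identity $a(1-b)-b(1-a)=a-b$. Condition (i) holds because $w_\pm>0$.

For (ii), consider the process on a finite ring and a bond in the state $(n,m)$. Divided by the weight of the configuration under $\nu_\rho$, the incoming probability flow due to this bond is
$$K^{-1}\big[m(K-n)w_+(n,m-1)+n(K-m)w_-(n-1,m)\big].$$
The outgoing flow is $(p_++p_-)(n,m)$. Since $w_+-w_-=B$, their difference equals $(g(m)-g(n))/K$ by (3.1). These differences sum to zero around the ring. Hence $\nu_\rho$ is invariant on every ring, and therefore on $\mathbb Z$. ∎

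From now on we use these rates, with $K$ a large multiple of $5$.

## 4. Soft maxima of the height function

### 4.1. Scores and their evolution

The height function $h=h_t$ is defined by
$$h_t(X-1)-h_t(X)=u_X(t),\qquad h_t(0)=h_0(0)+Q_t/K.$$
The constant $h_0(0)$ will be chosen in each case. A jump from $X$ to $X+1$ increases $h(X)$ by $1/K$. We write
$$h^r(X)=h(X)+rX,\qquad G_X=G(u_X,u_{X+1}).$$

We use a parameter $\theta\ge1$ and an integer $T$, and we set $\tau=t+T$. *The parameters are taken large in the order $\theta$, then $K$, then $T$.*

A *score* is a function
$$\Phi(\mathbf X)=\sum_{i=1}^k\big(c_i\,h(X_i)+\psi_i(\tau,X_i)\big),\qquad k\le3,$$
where $\mathbf X=(X_1,\dots,X_k)$ ranges over a fixed subset of $\mathbb Z^k$, and $|c_i|\le2$, $|\partial_\tau\psi_i|\le2$. We call the $X_i$ *pointers*. The *drift* of the score is
$$\dot\Phi(\mathbf X)=\sum_i\big(c_iG_{X_i}+\partial_\tau\psi_i(\tau,X_i)\big),$$
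so $|\dot\Phi|\le C$. Its *soft maximum* is
$$\operatorname{smax}\Phi=\frac1\theta\log\sum_{\mathbf X}e^{\theta\Phi(\mathbf X)}\ \ge\ \sup_{\mathbf X}\Phi(\mathbf X).$$
We write $\langle\cdot\rangle$ for the average under the probability weights proportional to $e^{\theta\Phi}$.

We will also need one *nested* soft maximum, of the form
$$\operatorname{smax}_Z\big[h^r(Z)-\Pi(Z)\big],\qquad \Pi(Z)=\operatorname{smax}_{Y,X}\Psi(Z,Y,X),$$
where the inner sum converges for every configuration. In that case we put $\Phi=h^r(Z)-\Psi$. The average $\langle\cdot\rangle$ is then obtained by sampling $Z$ with the outer weights, and next $(Y,X)$ with the inner weights.

**Lemma 4.** *Let $S_t$ be a soft maximum, simple or nested, with $S_0<\infty$. If $K\ge K_0(\theta)$, then with probability at least $1-C/T$,*
$$\Big|S_t-S_0-\int_0^t\langle\dot\Phi\rangle_s\,ds\Big|\le\varepsilon\tau\qquad\text{for all }t\ge0.\tag{4.1}$$

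*Proof.* Suppose first that the sums are finite. Put
$$d_x=\sum_ic_i\mathbf 1_{\{X_i=x\}},\qquad n_x=\sum_i\mathbf 1_{\{X_i=x\}}.$$
For $K\ge\theta$, a jump across $(x,x+1)$ changes a simple soft maximum by
$$\frac1\theta\log\big\langle e^{\pm\theta d_x/K}\big\rangle=\pm\frac{\langle d_x\rangle}K+O\Big(\frac{\theta\langle n_x\rangle}{K^2}\Big).$$
Applying this expansion twice gives the same right-hand side in the nested case. Also, $\partial_\tau S=\langle\partial_\tau\Phi\rangle$ and $\sum_x\langle n_x\rangle\le3$.

By Lemma 3 and Dynkin's formula, for $K$ large the quantity inside the absolute value in (4.1) is the sum of a term bounded by $\varepsilon t/2$ and a martingale $M_t$ with $E[M_t^2]\le Ct$. Apply Doob's inequality on the intervals $\tau\in[2^jT,2^{j+1}T]$. It gives $|M_t|\le\varepsilon\tau/2$ for all $t$, outside an event of probability at most $C/T$.

For infinite sums, truncate, and remove the inner truncation first if there is one. With probability at least $1-C/T$, (4.1) holds for infinitely many of the truncations. On this event $S_t$ is finite for all $t$, so the weights converge in total variation. Dominated convergence concludes the proof. ∎

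### 4.2. Stable points

Call $\mathbf X$ *stable* if no admissible displacement of its pointers by at most one site each increases $\Phi$ by more than $\theta^{-1/2}$. Every unstable point has a neighbor whose weight is larger by a factor $e^{\sqrt\theta}$. So the unstable points have total weight at most $27e^{-\sqrt\theta}$. In the nested case we apply this observation to each of the two sums.

Our functions $\psi_i$ will be built from linear functions and from the convex function $\phi$ defined by $\phi(0)=0$ and $\phi'(z)=\min(z^+/\theta,2)$. It satisfies
$$2z^+-2\theta\le\phi(z)\le2z^+,$$
and $\phi'$ is Lipschitz with constant $1/\theta$.

We write $a\lesssim b$ if $a\le b+o(1)$ as $\theta\to\infty$, uniformly in $K$, $T$, $t$ and the configuration. By continuity and compactness, (G1)–(G3) remain true with $\lesssim$ in both the hypotheses and the conclusions.

Suppose that the pointers located at a site $X$ can be shifted together by $\pm1$, and that they contribute $c\,h(X)+\psi(\tau,X)$ to the score, with $c\ne0$. We call $r=\partial_X\psi(\tau,X)/c$ the *level* at $X$. At a stable point, comparison with the two shifts gives
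$$u_X\lesssim r\lesssim u_{X+1}\quad\text{if }c>0,\qquad\qquad u_X\gtrsim r\gtrsim u_{X+1}\quad\text{if }c<0.\tag{4.2}$$
In particular, $r$ is within $o(1)$ of $[0,1]$. We can apply (G2) in the first case and (G1) in the second.

A set of points is *negligible* if its weight tends to zero as $T\to\infty$, uniformly in $t$ and in the configurations under consideration. We will repeatedly use the following consequence of these definitions, and its analogue for lower bounds:
$$\dot\Phi\lesssim c\ \text{ at all stable points outside a negligible set}\quad\Longrightarrow\quad\langle\dot\Phi\rangle\le c+\varepsilon.\tag{4.3}$$

### 4.3. Initial configurations

We say that $\eta$ has *$T$-regular tails* if, for all $n\ge1$,
$$\sum_{i=0}^{n-1}u_{-T-i}\le0.04n+\frac{\varepsilon T}2,\qquad\Big|\sum_{i=1}^nu_{T+i}-0.75n\Big|\le0.04n+\frac{\varepsilon T}2.\tag{4.4}$$
Such a configuration is called

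- a *flow seed* if $u_x=0.4$ on $(-T,T]$;
- a *jam seed* if $u_x=0$ on $(-T,0]$ and $u_x=1$ on $(0,T]$.

We write $d(X)=(|X|-T)^+$.

## 5. The flowing case

**Proposition 1.** *Start from a flow seed. With probability at least $1-C/T$, for all $t\ge0$,*
$$Q_t/K\le3T-2.98\tau,\qquad\sum_{0<x\le\tau}u_x(t)\le\tfrac12\tau.$$

In this section we take $h_0(0)=-3T$, so that initially $h^{0.4}=-3T$ on $[-T,T]$. We work on the event where (4.1) holds for the three soft maxima defined below.

### 5.1. A lower bound on the height

**Lemma 5.** *For all $t\ge 0$ and $X\in\mathbb Z$,*
$$h^{0.4}(X)\ge-3.06\tau-1.6\,\big||X|-\tau\big|.\tag{5.1}$$

*Proof.* Let $\omega(z)=0.4z+\phi(-z)$, and consider the two scores
$$\Phi^\pm(X)=-h^{0.4}(X)-\omega(X\mp\tau).$$
At time $0$, (4.4) gives $\Phi^\pm(X)\le3T+\varepsilon T/2+2\theta-0.01\,d(X)$. Hence both soft maxima are initially at most $(3+\varepsilon)T$.

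The level at $X$ is $r=0.4+\omega'(X\mp\tau)\le0.8$. At a stable point, (4.2) and (G1) give
$$\dot\Phi^\pm=-G_X\pm(r-0.4)\lesssim\max_{0\le r'\le0.8}\big(-J(r')+|r'-0.4|\big)=3.05.$$
By (4.3) and (4.1), both soft maxima stay below $3.06\tau$. Since $\omega(z)\le1.6|z|$, this proves (5.1). ∎

### 5.2. An upper bound on the height

Define
$$h^-(X)=h^{0.2}(X)+\phi(-X-\tau),\qquad h^+(X)=h^{0.6}(X)+\phi(X-\tau).$$
For $Y\le X\le Y'$, consider the score
$$\Phi(Y,X,Y')=h^{0.4}(X)+\beta\big[h^-(X)-h^-(Y)\big]+\beta\big[h^+(X)-h^+(Y')\big],$$
and let $S=\operatorname{smax}\Phi$. The two brackets measure a pocket of low density to the left of $X$ and a pocket of high density to its right. Taking $Y=X=Y'$ shows that $h^{0.4}\le S$ everywhere.

At time $0$, (4.4) gives $h^{0.4}(X)\le-3T+\varepsilon T/2-0.3\,d(X)$. The first bracket is a sum, over $Y<x\le X$, of terms which are at most $0.2$. These terms are nonpositive on $(-T,T]$, and at most $-1$ for $x<-T-2\theta$. The bracket is therefore at most $C_\theta+2d(X)-d(Y)$. Similarly, the second bracket is at most $C_\theta+2d(X)-d(Y')$. Summing over the pointers, we obtain
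$$S_0\le(-3+\varepsilon)T.\tag{5.2}$$

**Lemma 6.** *At any time when $S\le-2.98\tau$, we have $\langle\dot\Phi\rangle\le-2.997+\varepsilon$.*

*Proof.* We first show that the set $\{Y<-\tau,\ Y'>\tau\}$ is negligible. If $X\le0$, then $h^+(X)\le h^{0.4}(X)\le-2.98\tau$. On the other hand, (5.1) gives, for $Y'>\tau$,
$$h^+(Y')\ge-3.06\tau+0.2\tau+0.4(Y'-\tau)-2\theta.$$
Thus the weight of $(Y,X,Y')$ is at most the weight of $(Y,X,X)$ multiplied by
$$\exp\big\{\theta\beta\big(-0.1\tau-0.4(Y'-\tau)+2\theta\big)\big\}.$$
The sum of these factors over $Y'>\tau$ tends to zero. If $X>0$, the same argument applies to $h^-$ and $Y<-\tau$.

Now consider a stable point outside this set. The level at $X$ is within $5\beta$ of $0.4$, where $J=-3$. Hence (G2) gives
$$u_{X+1}\gtrsim0.35,\qquad G_X\lesssim\max\big(-3,f(u_{X+1})\big)\le0.\tag{5.3}$$
Moreover,
$$\dot\Phi\le G_X+\beta(G_X-G_Y)+\beta(G_X-G_{Y'})+4\beta.$$
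If $Y=X$, the difference $G_X-G_Y$ vanishes. If $Y<X$, then (G1) and (5.3) give $G_X-G_Y\lesssim A$, because $J\ge-A$. The same holds for $Y'$.

At least one of the following four cases occurs.

- $-\tau\le Y<X$. The level at $Y$ is $0.2$, so $G_Y\gtrsim H$.
- $X<Y'\le\tau$. The level at $Y'$ is $0.6$, so $G_{Y'}\gtrsim H$.
- $-\tau\le Y=X$. Stability under $Y\to Y-1$ gives $u_X\gtrsim0.2$. The second part of (G2) then gives $G_X\lesssim-3$.
- $X=Y'\le\tau$. Stability under $Y'\to Y'+1$ gives $u_{X+1}\lesssim0.6$. Then (5.3) gives $G_X\lesssim-3$.

Since $\beta H=10$, in each case
$$\dot\Phi\lesssim-3+\beta(2A+4)\le-2.997.$$
We conclude by (4.3). ∎

### 5.3. Proof of Proposition 1

Let $t^*$ be the infimum of the times at which $S>-2.98\tau$. By (5.2), Lemma 6, (4.1) and the bound $|\dot\Phi|\le C$,
$$S_t\le(-2.997+2\varepsilon)\tau+C\qquad\text{for }t\le t^*+1.$$
For large $T$, this forces $t^*=\infty$. Hence $h^{0.4}\le-2.98\tau$ everywhere and at all times.

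At $X=0$, this is the bound on $Q_t$. Together with (5.1), it also gives
$$\sum_{0<x\le\tau}u_x=h(0)-h(\lfloor\tau\rfloor)\le(0.4+3.06-2.98)\tau+C\le\tfrac12\tau.\qquad∎$$

## 6. The jammed case

**Proposition 2.** *Start from a jam seed. With probability at least $1-C/T$, for all $t\ge0$,*
$$Q_t/K\ge-0.1\tau,\qquad\sum_{0<x\le\tau}u_x(t)\ge\tfrac9{10}\tau.$$

In this section we take $h_0(0)=0$. We work on the event where (4.1) holds for the four soft maxima defined below.

### 6.1. The Lyapunov functions

First take the scores $h^r(X)$, for $r=0.05$ and $r=0.15$. By (4.4), their soft maxima are initially at most $\varepsilon T$. Since $J(r)=0$, (G2) gives $G_X\lesssim0$ at stable points. So both soft maxima stay below $2\varepsilon\tau$, and therefore
$$h^{0.1}(Z)\le0.001\tau-0.05|Z|\qquad\text{for all }Z\text{ and }t.\tag{6.1}$$

Write
$$D(Y,X)=h^{0.2}(X)-h^{0.2}(Y)=\sum_{Y<x\le X}(0.2-u_x).$$
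The growth of the jam is controlled by $R=\operatorname{smax}\Phi^R$, where
$$\Phi^R(Y,X)=h^{0.7}(X)-\phi(\tau-X)+\beta D(Y,X),\qquad0\le Y\le X.$$

The wall is controlled by a nested soft maximum. Put $\hat h(X)=h^{0.9}(X)-\phi(X-\tau)$, and for $Z\le Y\le X$ let
$$\Psi(Z,Y,X)=\alpha\big[\hat h(X)-\hat h(Z)\big]+\beta D(Y,X).$$
Define
$$\Pi(Z)=\operatorname{smax}_{Y,X}\Psi(Z,Y,X),\qquad W=\operatorname{smax}_Z\big[h^{0.1}(Z)-\Pi(Z)\big],$$
and write $\Phi^W=h^{0.1}(Z)-\Psi$. The inner sum converges because of the term $\phi$. Also $\Pi\ge0$, since $\Psi(Z,Z,Z)=0$, so $W$ is initially finite.

At time $0$, the form of the seed and (4.4) give
$$\Phi^R(Y,X)\le-0.3T+\varepsilon T/2+2\theta-0.009\,d(X),\qquad\Psi(0,Y,X)\le C_\theta-0.1\alpha X.$$
Consequently,
$$R_0\le(-0.3+\varepsilon)T,\qquad W_0\ge-\Pi(0)\ge-\varepsilon T.\tag{6.2}$$

### 6.2. Drift estimates

Throughout this subsection, we consider a time at which
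$$R\le-0.299\tau\qquad\text{and}\qquad W\ge-0.001\tau.\tag{6.3}$$
Taking $Y=X$ in $\Phi^R$ gives
$$h^{0.7}(X)\le-0.299\tau\qquad\text{for }X\ge\tau.\tag{6.4}$$

Call $Z$ *good* if $h^{0.1}(Z)\ge-0.002\tau$. By (6.1) and (6.3), a site which is not good has outer weight at most
$$\exp\big\{\theta\min(-0.001\tau,\ 0.002\tau-0.05|Z|)\big\}.$$
These sites therefore form a negligible set, and in particular a good site exists. By (6.1), every good $Z$ satisfies
$$|Z|\le0.06\tau,\qquad\hat h(Z)\ge-0.05\tau.\tag{6.5}$$
Since $h^{0.1}$ is $1$-Lipschitz, we also get
$$h(0)\ge-0.062\tau.\tag{6.6}$$

**Lemma 7.** *Under (6.3), $\langle\dot\Phi^R\rangle\le-0.3+\varepsilon$.*

*Proof.* If $X<\tau-2\theta-1$, the move $X\to X+1$ increases the score by more than $1$. So stable points have $X\ge\tau-2\theta-1$. For such $X$, (6.3) and (6.6) give
$$D(0,X)=h^{0.7}(X)-0.5X-h(0)\le C_\theta-0.5X.$$
Comparing $(0,X)$ with $(X,X)$, we see that the stable points with $Y=0$ form a negligible set.

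Consider a stable point with $Y>0$, and put $r=0.7+\phi'(\tau-X)$. Then
$$\dot\Phi^R=G_X-(r-0.7)+\beta(G_X-G_Y).$$

- Suppose $Y=X$. Stability under $Y\to Y-1$ gives $u_X\gtrsim0.2$. The level at $X$ is $r$. Since $J(r')\le r'-1$ on $[0.7,1]$, the second part of (G2) gives $\dot\Phi^R\lesssim-0.3$.
- Suppose $Y<X$. Then $G_Y\gtrsim H$ by (G1). The level at $X$ is $(r+0.2\beta)/(1+\beta)\ge0.65$. Since $J\le0$ on $[0.65,1]$, we have $G_X\lesssim0$. Hence $\dot\Phi^R\lesssim-\beta H=-10$.

We conclude by (4.3). ∎

**Lemma 8.** *Under (6.3), $\langle\dot\Phi^W\rangle\ge-\varepsilon$.*

*Proof.* Let $Z$ be good and let $X>\tau$. By (6.4),
$$\hat h(X)\le-0.099\tau-1.8(X-\tau)+2\theta.$$
Using (6.5) and $D(Y,X)\le X-Z$, we obtain
$$\Psi(Z,Y,X)\le\alpha\big[-0.04\tau-(X-\tau)+2\theta\big].$$
As $\Pi(Z)\ge0$, the set $\{X>\tau\}$ is negligible. We may therefore assume that $X\le\tau$, in which case
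$$\dot\Phi^W=G_Z-\alpha(G_X-G_Z)-\beta(G_X-G_Y).\tag{6.7}$$

Next we use the stability of the outer pointer. The map $(Y,X)\mapsto(Y\vee Z,X\vee Z)$ sends the indices of $\Pi(Z-1)$ to those of $\Pi(Z)$, and is at most three-to-one. Moreover,
$$\Psi(Z-1,Y,X)-\Psi(Z,Y\vee Z,X\vee Z)\le0.9\alpha+0.2\beta\le\alpha.$$
Hence $\Pi(Z-1)\le\Pi(Z)+\alpha+\theta^{-1}\log3$. Stability under $Z\to Z-1$ then gives $u_Z\lesssim0.1+\alpha<0.11$. By (G3),
$$G_Z\gtrsim f(u_{Z+1})\ge-3.\tag{6.8}$$

Finally, let $(Y,X)$ be stable for the inner sum. If $Y<X$, the level at $X$ is $(0.9\alpha+0.2\beta)/(\alpha+\beta)\in[0.8,0.9]$, so $G_X\lesssim0$. There are four cases.

- $Z=Y=X$. Shifting $Y$ and $X$ together to the right shows that $u_{Z+1}\gtrsim0.9$. By (6.8), $\dot\Phi^W=G_Z\gtrsim0$.
- $Z=Y<X$. Stability under $Y\to Y+1$ gives $u_{Z+1}\lesssim0.2$, so $G_Z\gtrsim0$ by (6.8). Then $\dot\Phi^W=(1+\alpha+\beta)G_Z-(\alpha+\beta)G_X\gtrsim0$.
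- $Z<Y<X$. Here $G_Y\gtrsim H$, so (6.7) gives $\dot\Phi^W\gtrsim-3(1+\alpha)+\beta H>0$.
- $Z<Y=X$. Stability under $Y\to Y-1$ gives $u_X\gtrsim0.2$. The level at $X$ is $0.9$, so $G_X\lesssim-A$ by the second part of (G2). Hence $\dot\Phi^W\gtrsim-3(1+\alpha)+\alpha A>0$.

We conclude by (4.3). ∎

### 6.3. Proof of Proposition 2

Let $t^*$ be the infimum of the times at which (6.3) fails. By (6.2), Lemmas 7 and 8, and (4.1), for $t\le t^*+1$ we have
$$R_t\le(-0.3+2\varepsilon)\tau+C,\qquad W_t\ge-2\varepsilon\tau-C.$$
For large $T$, this forces $t^*=\infty$. So (6.4) and (6.6) hold at all times.

Inequality (6.6) is the required bound on $Q_t$. Inequality (6.4) gives $h(\lceil\tau\rceil)\le-0.999\tau$, and therefore
$$\sum_{0<x\le\tau}u_x\ge h(0)-h(\lceil\tau\rceil)-1\ge0.937\tau-1\ge\tfrac9{10}\tau.\qquad∎$$

## 7. Proof of Theorems 1 and 2

Fix $\theta$ and $K$ so that Propositions 1 and 2 hold for all large $T$. By Lemma 3, the corresponding process is regular.

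### 7.1. Proof of Theorem 1

The conclusions of Propositions 1 and 2 imply $\mathsf{Flow}$ and $\mathsf{Jam}$ respectively, and these two events are unaffected by a shift of time. By the Markov property, it suffices to show that, for large $T$, the configuration $\eta(1)$ is a seed of either prescribed type with positive probability.

Take $h_0(0)=0$. By assumption, $h_0(X)=-\rho_\pm X+o(|X|)$ as $X\to\pm\infty$. The total mass $\sum u_x$ in $(-T,T^2]$ is therefore $(\rho_++o(1))T^2$.

Choose a target configuration on $(-T,T^2]$ with the same number of particles. It agrees with the desired seed on $(-T,T]$, and its remaining particles are spread evenly over $(T,T^2]$, so that the partial sums of $u$ there are within $1$ of a linear function. The slope of this function is $\rho_++o(1)$.

Construct the process from independent marked Poisson clocks of bounded rate, one for each bond. Let $N_X$ be the number of rings of the bond $(X,X+1)$ during $[0,1]$. Consider the following events:

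1. $N_{-T}=N_{T^2}=0$.
2. $N_X\le\sqrt{|X|}$ for all $X<-T$ and all $X>T^2$.
3. The clocks inside $(-T,T^2]$ bring the closed system on this interval to the target configuration at time $1$.

These events are independent. Each has positive probability when $T$ is large. For the third, this follows from condition (i) of Definition 1, which makes the closed system irreducible.

On their intersection, $h_1(X)=-\rho_\pm X+o(|X|)$ as $T\to\infty$, uniformly over $X\le-T$ and $X\ge T^2$. Also $h_1(T)=O(T)$. Since $\rho_-<0.04$ and $|\rho_+-0.75|<0.04$, the inequalities (4.4) hold for $\eta(1)$ when $T$ is large. Thus $\eta(1)$ is a seed of the prescribed type. ∎

### 7.2. Proof of Theorem 2

Every limit point $\pi$ has a density bounded by $1$. Hence, along the corresponding subsequence, $\pi_t^N((0,t])=t\,m_{Nt}$ converges in law to $\pi([0,t])$.

(I) Almost every configuration under $\mu$ has densities $(\rho_-,\rho_+)$. By Theorem 1,
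$$c=\min\big(\mathbb P_\mu(\mathsf{Flow}),\ \mathbb P_\mu(\mathsf{Jam})\big)>0.$$
The portmanteau theorem then gives (2.2).

(II) Sample a configuration from $\mu$. With probability $\lambda$, overwrite the sites in $(-T_N,T_N]$ with the pattern of a flow seed. Otherwise, overwrite them with the pattern of a jam seed. By the strong law of large numbers, the tails are $T_N$-regular with probability tending to one.

Since $T_N=o(N)$, Propositions 1 and 2 show that the two probabilities in (2.2) are at least $\lambda$ and $1-\lambda$ respectively. The two events are disjoint, so equality holds. ∎
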